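\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{N-1}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ve}{\varepsilon}
\newcommand{\oB}{\overline{B}}

\title[Uniqueness for mean curvature flows with white noise]{Almost sure geometric uniqueness for anisotropic mean curvature flows with a white noise forcing term}
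\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Anisotropic mean curvature flow; fattening; regularization by noise; level set approach; pathwise viscosity solution; threshold dynamics.}
\subjclass[2020]{35D40, 35R60, 53E10, 60H15, 60H50}

\begin{document}

\begin{abstract}
We prove that a nondegenerate forcing term which is white in time almost surely prevents the fattening of fronts moving by anisotropic mean curvature. This holds in every dimension, for all times, for arbitrarily weak noise and for every compact porous initial front, whereas the results of \cite{DLN,SY} concern special planar configurations. The noise may depend on the position, and the evolution is H\"older continuous, in probability, with respect to the initial front. For the isotropic flow with forcing term $\ve\dot W$ we also prove that threshold dynamics with a random threshold converges, and that porosity can be weakened to the vanishing of the Lebesgue measure if and only if $\ve^{2}=2$.
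\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General discussion}
This paper is about the uniqueness, past singularities, of hypersurfaces whose normal velocity is an anisotropic mean curvature plus a random force. Let us first recall where the question comes from. In 1991, Evans and Spruck \cite{ES} and Chen, Giga and Goto \cite{CGG} defined mean curvature flow for all times as the zero level set of a viscosity solution. This set may develop an interior. The phenomenon is called fattening, and it means that the geometric evolution is not unique \cite{BSS}. It occurs for a figure eight \cite{ES}, for two circles driven by a force \cite{BP}, and even for smooth closed surfaces in $\R^{3}$ without force \cite{IW}. For a prescribed initial front it has been excluded under geometric conditions on the front \cite{BSS} or on its later singularities \cite{HW}.

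Random perturbations of the flow were introduced by Yip \cite{Yip} and, in the level set framework, by Lions and Souganidis \cite{LS}. This raised the question of whether noise restores uniqueness. Dirr, Luckhaus and Novaga \cite{DLN} studied the example of the two circles. They showed that vanishing noise selects the two extremal evolutions, and obtained partial results for noise of fixed size. Souganidis and Yip \cite{SY} proved almost sure uniqueness for particular evolutions of planar curves. In both papers the noise is constant in space. These examples are regarded as evidence that the flow is generically well posed (see, for instance, \cite[Section~1.2]{FHLS}), but we know of no such theorem for general initial fronts, even smooth ones. Here we give an affirmative answer for all porous fronts in all dimensions. We also show that for fronts which are merely Lebesgue negligible the answer is negative, except for one intensity of the noise.

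Our starting point is the work of Bulanyi and Ruffini \cite{BR}, who obtain forced anisotropic flows by shifting the threshold in the scheme of Merriman, Bence and Osher \cite{MBO}. They show that the distance between two nested evolutions with forces $g_{1}(t)$ and $g_{2}(t)$ is at least the initial distance plus $\int_{0}^{t}(g_{2}-g_{1})$, until they meet (\cite[Proposition~7.2]{BR}; a nonlocal version is in \cite{CNR}). They deduce uniqueness for convex sets by comparing the flow with a dilated copy, which is driven by a modified force. Their estimate involves only the \emph{primitive} of the force, so it makes sense for white noise. Moreover, a white noise can be modified without changing its law. This freedom will take the place of convexity.

\subsection{Mathematical setting of the problem}
Let $N\geq2$, and let $W=(W_{1},\dotsc,W_{m})$ be a standard Brownian motion. We consider the level set equation
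\begin{equation}\label{spde}
du=F(D^{2}u,Du,x,t)\,dt+\sum_{k=1}^{m}H_{k}(x,Du)\circ dW_{k}\quad\text{in }\R^{N}\times(0,+\infty),
\end{equation}
where $F(A,p,x,t)=\tr(\sigma(p)\sigma(p)^{\mathrm T}A)+g(x,t,p)$. Throughout the paper we assume that
\begin{itemize}
\item the $N\times N$ matrix $\sigma$ is positively $0$-homogeneous, Lipschitz on $\Sp$, and $\sigma(p)^{\mathrm T}p=0$;
\item $g$ is continuous and positively $1$-homogeneous in $p$, and for $|p|=1$ it is bounded and Lipschitz in $(x,p)$, uniformly in $t$;
\item each $H_{k}$ is positively $1$-homogeneous in $p$, and on $\R^{N}\times\Sp$ it is smooth and bounded together with each of its derivatives.
\end{itemize}
The choice $H_{k}=b_{k}(x)|p|$ adds the spatially correlated force $\sum_{k}b_{k}(x)\dot W_{k}$ to the normal velocity. If $H_{k}$ is linear in $p$, the front is transported by a stochastic flow, as in \cite{Yip}. The model case is
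\begin{equation}\label{model}
du=|Du|\dv\Bigl(\frac{Du}{|Du|}\Bigr)dt+\ve|Du|\circ dW,\qquad m=1,\quad\ve>0.
\end{equation}

Let $\cC$ be the space of continuous functions on $\R^{N}$ which are constant outside a bounded set. The meaning of \eqref{spde} is given by the next statement.

\begin{prop}\label{prop exist}
Almost surely, for every $u_{0}\in\cC$, the viscosity solutions with initial datum $u_{0}$ of the equations obtained from \eqref{spde} by replacing $W$ with its dyadic piecewise linear interpolations converge uniformly on $\R^{N}\times[0,T]$, for every $T>0$.
\end{prop}

We call the limit $u$ the solution of \eqref{spde}. For Hamiltonians independent of $x$, this is the notion of \cite{LS}. Certain Hamiltonians depending on $x$ are treated in \cite{CFO,FGLS,Seeger}; we have no reference for the present generality and include a proof. When speaking of fronts, we assume that $u_{0}\in\cC$ is negative outside a bounded set and vanishes somewhere, and we put
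\[
\Omega_{t}=\{u(\cdot,t)>0\},\qquad\Gamma_{t}=\{u(\cdot,t)=0\}.
\]
These sets depend only on $\Omega_{0}$, $\Gamma_{0}$ and $W$ (see Lemma~\ref{lem incl}). We may therefore always arrange that
\begin{equation}\label{sdist}
|u_{0}|=\min\{\dist(\cdot,\Gamma_{0}),1\}.
\end{equation}

\subsection{Main results}
We say that $\Gamma_{0}$ is \emph{porous} if, for some $\kappa_{0}\in(0,1)$, every open ball of radius $r\leq1$ contains an open ball of radius $\kappa_{0}r$ which does not meet $\Gamma_{0}$. Finite unions of compact Lipschitz hypersurfaces are porous, however they touch or cross, and so are fractals such as the von Koch curve. For $c\in\R^{m}$ we write $H_{c}=\sum_{k}c_{k}H_{k}$.

\begin{theorem}\label{mainthm}
Assume that, for some $c\in\R^{m}$, one of the following conditions holds:
\begin{enumerate}
\item[(a)] $\Gamma_{0}$ is porous, and $H_{c}(x,p)>0$ for all $x\in\Gamma_{0}$ and $p\neq0$;
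\item[(b)] $\Omega_{0}$ is of class $C^{2}$ with inner normal $\nu$, $\Gamma_{0}=\partial\Omega_{0}$, and $H_{c}(x,\nu(x))>0$ for all $x\in\Gamma_{0}$.
\end{enumerate}
Then, almost surely, $\Gamma_{t}$ has empty interior for all $t>0$, and
\begin{equation}\label{nofat}
\{u=0\}=\partial\{u>0\}=\partial\{u<0\}\quad\text{in }\R^{N}\times(0,+\infty).
\end{equation}
For each $t>0$, almost surely, $\Gamma_{t}=\partial\Omega_{t}$ and $\Gamma_{t}$ has zero Lebesgue measure. Moreover, if \eqref{sdist} holds, there are $C,\gamma>0$ such that
\begin{equation}\label{holder}
\PP(|u(x,t)|\leq\delta)\leq C\Bigl(\frac{\delta}{\min\{1,\sqrt t\}}\Bigr)^{\gamma}\quad\text{for all }x\in\R^{N}\text{ and }t,\delta>0.
\end{equation}
\end{theorem}

For \eqref{model}, the condition on $H_{c}$ holds for every $\ve>0$. Some condition of this kind is necessary, since the noise given by $H_{k}=p_{k}$, with $g=0$, only translates the deterministic flow. The bound \eqref{holder} is a stability estimate through all singularities. Indeed, if an open set $\Omega_{0}'$ differs from $\Omega_{0}$ only at distance less than $\delta<1$ from $\Gamma_{0}$, then $\Omega_{t}\triangle\Omega_{t}'\subset\{|u(\cdot,t)|\leq\delta\}$. The noise also gives the front a finite area, even if it is initially a fractal.

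\begin{cor}\label{cor area}
Assume that $\Gamma_{0}$ is porous, that $g$ and the $H_{k}$ do not depend on $x$, and that $H_{c}(p)\geq|p|$. Then $\PP(\dist(x,\Gamma_{t})\leq r)\leq|c|r/\sqrt t$ for all $x\in\R^{N}$ and $r,t>0$. In particular, for each $t>0$, almost surely $\mathcal H^{N-1}(\Gamma_{t})<+\infty$.
\end{cor}

Our other two results concern \eqref{model}. Let $\Phi$ be the standard normal distribution function. Given a time step $h>0$, we set $\Omega^{h}_{0}=\Omega_{0}$ and
\begin{equation}\label{scheme}
\Omega^{h}_{n+1}=\bigl\{e^{h\Delta}\mathbf 1_{\Omega^{h}_{n}}>\Phi(-\xi_{n})\bigr\},\qquad\xi_{n}=\ve\,\frac{W((n+1)h)-W(nh)}{\sqrt{2h}}.
\end{equation}
As in \cite{BR}, the force acts by shifting the threshold. Here the shift does not tend to zero with $h$.

\begin{theorem}\label{thm scheme}
Let $u$ solve \eqref{model}. Almost surely, as $h\to0+$, the functions $\mathbf 1_{\Omega^{h}_{\lfloor t/h\rfloor}}(x)$ converge locally uniformly to $1$ in $\{u>0\}$ and to $0$ in $\{u<0\}$. In particular, if $\Gamma_{0}$ is porous, then for each $t>0$, almost surely, $\Omega^{h}_{\lfloor t/h\rfloor}\to\Omega_{t}$ in $L^{1}_{\mathrm{loc}}(\R^{N})$.
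\end{theorem}

\begin{theorem}\label{thm null}
Let $u$ solve \eqref{model}.
\begin{enumerate}
\item[(i)] If $\ve^{2}=2$, then $\PP(x\in\Gamma_{t})=e^{t\Delta}\mathbf 1_{\Gamma_{0}}(x)$. Thus, if $|\Gamma_{0}|=0$, then $|\Gamma_{t}|=0$ almost surely for each $t$, and almost surely no $\Gamma_{t}$ has an interior point.
\item[(ii)] If $\ve^{2}\neq2$, then for each $\eta>0$ there is a bounded open set $\Omega_{0}$ such that $\Gamma_{0}=\partial\Omega_{0}$ has zero Lebesgue measure and $\Gamma_{1}$ contains the unit ball with probability at least $1-\eta$.
\end{enumerate}
\end{theorem}

Let us describe the proofs and the origin of their ingredients. We first extend the distance estimate of \cite{BR}, up to a constant factor, to forces depending on the position (see Proposition~\ref{prop dist}). For this we use a test function transported by characteristics, a device due to Lions and Souganidis \cite{LS}. We then show that after a fast excursion of $W$ the largest evolution driven by $-W$ lies inside the smallest one driven by $W$ (see Lemma~\ref{lem swap}). Such excursions occur at arbitrarily small scales. A coupling by reflection (see, for instance, \cite{LR}) then shows that the largest and the smallest evolution have the same law; being ordered, they coincide. Theorem~\ref{thm scheme} follows from a discrete form of the distance estimate (see \eqref{discdist}), which removes the noise and makes the method of Barles and Souganidis \cite{BS} applicable. For $\ve^{2}=2$ the threshold is uniformly distributed, and \eqref{scheme} is the evolving set process of Morris and Peres \cite{MP}. The corresponding duality between heat flow and stochastic curvature flow was found, for smooth evolutions, by Coulibaly-Pasquier and Miclo \cite{CM}. We do not treat noise which is also white in space, and we do not claim that $\gamma$ is optimal.

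\section{Preliminaries}

\subsection{Conventions and Notation}
\emph{Conventions:} the letter $C$ stands for a positive constant which may change from line to line. A path is a continuous map $[0,+\infty)\to\R^{m}$ vanishing at $0$; it is called \emph{regular} if it is piecewise $C^{1}$.

\noindent\emph{Notation:} $B_{r}(x)$ and $\oB_{r}(x)$ are the open and closed balls, $B_{r}=B_{r}(0)$, $|E|$ is the Lebesgue measure of $E$, and $(\cF_{t})$ is the augmented filtration of $W$. For $r\geq0$ we set
\[
R_{r}f(x)=\max_{\oB_{r}(x)}f,\qquad R_{-r}f(x)=\min_{\oB_{r}(x)}f.
\]
Note that $R_{r}R_{-r}f\leq f$, and that $R_{a}R_{b}=R_{a+b}$ if $ab\geq0$. The norm of $C^{3}(\R^{N}\times\Sp)$ is denoted by $\|\cdot\|$.

\subsection{Definitions and known results}
For a regular path $\zeta$, consider the geometric equation
\begin{equation}\label{pde}
\partial_{t}u=F(D^{2}u,Du,x,t)+\sum_{k}H_{k}(x,Du)\dot\zeta_{k}(t),
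\end{equation}
solved successively on the intervals where $\zeta$ is $C^{1}$. We use the following facts \cite{BSS,CGG,GGIS}. For every bounded uniformly continuous datum $f$ at time $s$, there is a unique bounded viscosity solution $S^{\zeta}_{s,t}f$, which is uniformly continuous for bounded $t$. It lies above each bounded subsolution, and below each bounded supersolution, which is so ordered with $f$ at time $s$. Subsolutions and supersolutions are preserved by composition with continuous nondecreasing functions $\vartheta$. Consequently,
\begin{equation}\label{axioms}
f\leq f'\Rightarrow S_{s,t}f\leq S_{s,t}f',\qquad S_{s,t}(\vartheta\circ f)=\vartheta\circ S_{s,t}f,\qquad S_{\tau,t}S_{s,\tau}=S_{s,t},
\end{equation}
and $S_{s,t}$ is a contraction in the uniform norm.

\begin{rem}\label{rem sym}
If $u$ solves \eqref{pde}, then $-u$ solves the equation of the same class with coefficients $\sigma(-p)$, $-g(x,t,-p)$, $H_{k}(x,-p)$ and with the path $-\zeta$. Thus each statement about superlevel sets has a counterpart for sublevel sets.
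\end{rem}

Let $V_{k}=(-D_{p}H_{k},D_{x}H_{k})$, and let $\psi^{\zeta}_{s,t}$ be the flow of $\sum_{k}\dot\zeta_{k}V_{k}$ on $\R^{N}\times(\R^{N}\setminus\{0\})$. In the variables $(x,p/|p|,\ln|p|)$, the fields $V_{k}$ are bounded together with each of their derivatives.

\begin{defn}
A path $w$ is \emph{admissible} if its dyadic piecewise linear interpolations $w^{n}$ converge as rough paths, in $5/2$-variation, on bounded intervals. We denote by $[w]_{s,t}$ the homogeneous $5/2$-variation norm of the limit on $[s,t]$.
\end{defn}

We need only the following facts about rough paths \cite[Chapters~8, 10, 11 and~13]{FV}. Regular paths are admissible, and $[\zeta]_{s,t}$ is at most the length of $\zeta|_{[s,t]}$. Brownian motion is almost surely admissible, the limit being its Stratonovich lift. The quantity $[w]_{s,t}=[-w]_{s,t}$ is continuous in $(s,t)$, vanishes for $s=t$, is subadditive over adjacent intervals, is $1$-homogeneous in $w$, and bounds $|w(t)-w(s)|$. For admissible $w$, the flows $\psi^{w^{n}}_{s,t}$ converge in $\|\cdot\|$, uniformly for bounded $s\leq t$, to a flow $\psi^{w}_{s,t}$, which is continuous in $(s,t)$ and depends only on the increments of $w$ in $[s,t]$. Finally,
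\begin{equation}\label{euler}
\Bigl\|\psi^{w}_{s,t}-\Id-\sum_{k}(w_{k}(t)-w_{k}(s))V_{k}\Bigr\|\leq C[w]_{s,t}^{2}\quad\text{if }[w]_{s,t}\leq1.
\end{equation}
The last two facts are Lyons' continuity theorem and the Euler estimate, applied to the system satisfied by the flow and its first three derivatives.

\section{The distance between two evolutions}

\subsection{The speed of balls}

\begin{lemma}\label{lem balls}
There is $C_{1}>0$, depending only on $F$, with the following property. Let $\zeta$ be regular, $y\in\R^{N}$, $\rho\in(0,1]$, and let $\varrho:[s,t]\to[\rho,+\infty)$ be piecewise $C^{1}$ with
\[
\dot\varrho\leq-\frac{C_{1}}{\rho}+\min\Bigl\{\sum_{k}H_{k}(x,p)\dot\zeta_{k}:|x-y|\leq\varrho,\ |p|=1\Bigr\}.
\]
If $f\geq a$ on $\oB_{\varrho(s)}(y)$, then $S^{\zeta}_{s,t}f\geq a$ on $\oB_{\varrho(t)}(y)$.
\end{lemma}

\begin{proof}
We may assume that $a>\inf f$. For $C_{1}$ large, $\varrho-|x-y|$ is a strict classical subsolution of \eqref{pde} where $\rho/2\leq|x-y|\leq\varrho$. Compose it with a continuous nondecreasing function equal to $\inf f$ on $(-\infty,0]$ and to $a$ on $[\kappa,+\infty)$, where $0<\kappa<\rho/2$. The result is a subsolution in the whole space and lies below $f$ at time $s$. We conclude by comparison, letting $\kappa\to0+$.
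\end{proof}

Applying the lemma and Remark~\ref{rem sym} to large balls, we see that for $f\in\cC$ and bounded $t$ the function $S^{\zeta}_{s,t}f$ coincides with $f$ outside a fixed ball.

\subsection{The distance estimate}

\begin{prop}\label{prop dist}
There is $\eta_{0}\in(0,1)$, depending only on $F$, with the following property. Let $\zeta,\zeta'$ be regular, $r\in(0,1]$ and $0\leq t-s\leq\eta_{0}$. Assume that, for all $\tau\in[s,t]$,
\[
\|\psi^{\zeta}_{s,\tau}-\Id\|<\eta_{0},\qquad\|\psi^{\zeta'}_{s,\tau}-\Id\|<\eta_{0},\qquad\|\psi^{\zeta}_{s,\tau}-\psi^{\zeta'}_{s,\tau}\|<\eta_{0}r.
\]
Then $R_{r/8}S^{\zeta}_{s,t}f\leq S^{\zeta'}_{s,t}R_{r}f$ for every $f\in\cC$.
\end{prop}

\begin{proof}
\emph{Step 1: a test function.} We solve by characteristics the problem
\begin{equation}\label{doubled}
\partial_{\tau}\varphi=\mathcal K[\varphi]:=\sum_{k}\bigl(H_{k}(x,D_{x}\varphi)\dot\zeta_{k}-H_{k}(y,-D_{y}\varphi)\dot\zeta'_{k}\bigr),\qquad\varphi(x,y,s)=|x-y|.
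\end{equation}
Along characteristics, $(x,D_{x}\varphi)$ and $(y,-D_{y}\varphi)$ move by $\psi^{\zeta}_{s,\tau}$ and $\psi^{\zeta'}_{s,\tau}$, and $\varphi$ is constant by homogeneity. Let $\mathsf x_{\tau}$ and $\mathsf x'_{\tau}$ be the position components of these flows. In the variables $y$ and $z=(x-y)/r$, with $\hat z=z/|z|$, the projected characteristics are
\[
\Theta_{\tau}(y,z)=\Bigl(\mathsf x'_{\tau}(y,\hat z),\ \frac{\mathsf x_{\tau}(y+rz,\hat z)-\mathsf x'_{\tau}(y,\hat z)}{r}\Bigr).
\]
The second component equals
\[
z+\int_{0}^{1}(D_{x}\mathsf x_{\tau}-\Id)(y+\lambda rz,\hat z)\,z\,d\lambda+\frac{(\mathsf x_{\tau}-\mathsf x'_{\tau})(y,\hat z)}{r}.
\]
Hence the $C^{2}$ norm of $\Theta_{\tau}-\Id$ on $\{1/32\leq|z|\leq3\}$ is at most $C\eta_{0}$, with $C$ independent of $r$. Multiply $\Theta_{\tau}-\Id$ by a cutoff function of $z$ supported in this set and equal to $1$ on $\{1/16\leq|z|\leq2\}$. For small $\eta_{0}$ the modified map is a diffeomorphism of $\R^{2N}$, whose inverse sends $\Sigma=\{1/10\leq|z|\leq3/2\}$ into the region where nothing was modified. We therefore obtain a classical solution of \eqref{doubled} on $\Sigma$, of the form
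\[
\varphi(x,y,\tau)=r\phi_{\tau}(y,z),\qquad\phi_{\tau}=|z|\circ\Theta_{\tau}^{-1},\qquad\bigl\|\phi_{\tau}-|z|\bigr\|_{C^{2}(\Sigma)}\leq C\eta_{0}\leq\frac1{50}.
\]
Put $p=D_{x}\varphi=D_{z}\phi_{\tau}$ and $q=-D_{y}\varphi=D_{z}\phi_{\tau}-rD_{y}\phi_{\tau}$. On $\Sigma$ we have $|p|,|q|\in[1/2,2]$ and
\begin{equation}\label{testbounds}
\varphi\geq\frac r{20},\qquad|p-q|\leq Cr,\qquad\langle D^{2}\varphi\,(e,e'),(e,e')\rangle\leq C\Bigl(r|e'|^{2}+\frac{|e-e'|^{2}}{r}\Bigr)
\end{equation}
for all $e,e'\in\R^{N}$.

\emph{Step 2: comparison.} Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,1/4]$ and $\chi=\osc f$ on $[1/2,+\infty)$. Set
\[
\Psi=\chi\bigl(e^{C_{0}(\tau-s)}\varphi/r\bigr),
\]
where $C_{0}$, depending only on $F$, is chosen below, and $\eta_{0}$ is so small that $e^{C_{0}\eta_{0}}\leq3/2$. The function $\Psi$ extends smoothly in $(x,y)$ by $0$ for $|z|\leq1/8$ and by $\osc f$ for $|z|\geq1$. With $u=S^{\zeta}_{s,\cdot}f$ and $v=S^{\zeta'}_{s,\cdot}R_{r}f$, it suffices to prove that
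\begin{equation}\label{claim}
u(x,\tau)-v(y,\tau)\leq\Psi(x,y,\tau).
\end{equation}
This holds for $\tau=s$, for $|z|\geq1$, and for $(x,y)$ outside a bounded set. Suppose that it holds at the beginning of an interval $[s_{1},s_{2}]$ on which both paths are $C^{1}$, and fails inside. Then, for small $\kappa>0$, the function $u-v-\Psi-\kappa/(s_{2}-\tau)$ attains a positive maximum at a time in $(s_{1},s_{2})$. By the theorem on sums \cite[Theorem~8.3]{CIL}, for every $\kappa'>0$ there are symmetric matrices $A,A'$ such that, at the maximum point, $\operatorname{diag}(A,-A')\leq D^{2}\Psi+\kappa'\Id$ and
\begin{equation}\label{sums}
\kappa+\partial_{\tau}\Psi-\mathcal K[\Psi]\leq F^{*}(A,D_{x}\Psi,x,\tau)-F_{*}(A',-D_{y}\Psi,y,\tau),
\end{equation}
where $F^{*}$ and $F_{*}$ are the semicontinuous envelopes of $F$.

\emph{Case 1:} $\chi'=0$ at that point, or the point is outside $\Sigma$. Since $\chi'\geq0$, $\chi''$ vanishes wherever $\chi'$ does. Thus $\partial_{\tau}\Psi$, $D\Psi$ and $D^{2}\Psi$ vanish, and \eqref{sums} gives $\kappa\leq C\kappa'$.

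\emph{Case 2:} $\lambda:=\chi'e^{C_{0}(\tau-s)}/r>0$. By \eqref{doubled}, the left-hand side of \eqref{sums} equals $\kappa+\lambda C_{0}\varphi$. We apply the matrix inequality to the vectors $(\sigma(p)e_{i},\sigma(q)e_{i})$, $i=1,\dotsc,N$. They are orthogonal to $D\varphi=(p,-q)$, so the term containing $\chi''$ drops out. By \eqref{testbounds} and the Lipschitz continuity of $\sigma$ and $g$, the right-hand side of \eqref{sums} is at most $C\lambda r+C\kappa'$. Choosing $C_{0}=20C$, we again find $\kappa\leq C\kappa'$.

As $\kappa'$ is arbitrary, both cases are impossible, and \eqref{claim} is proved.
\end{proof}

We reduce $\eta_{0}$ so that $\eta_{0}\leq1/(4C_{1})$. For the zero path, Lemma~\ref{lem balls} with $\rho=r/2$ gives $R_{-r}f\leq S^{0}_{s,t}f\leq R_{r}f$ whenever $r\leq1$ and $t-s\leq\eta_{0}r^{2}$. Comparing $\zeta$ with the zero path by Proposition~\ref{prop dist}, we obtain
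\begin{equation}\label{speed}
R_{-2r}f\leq S^{\zeta}_{s,t}f\leq R_{2r}f\quad\text{if }t-s\leq\eta_{0}r^{2}\text{ and }\max_{s\leq\tau\leq t}\|\psi^{\zeta}_{s,\tau}-\Id\|<\eta_{0}r.
\end{equation}

\subsection{Construction of the flow}

\begin{proof}[Proof of Proposition~\ref{prop exist}]
Let $w$ be admissible and let $f\in\cC$ have modulus of continuity $\omega$. Let $\zeta^{n}$ be any regular paths such that $\|\psi^{\zeta^{n}}_{a,b}-\psi^{w}_{a,b}\|\to0$ uniformly for $s\leq a\leq b\leq T$; for instance, $\zeta^{n}=w^{n}$. By \eqref{euler}, we can divide $[s,T]$ into $J$ intervals of length at most $\eta_{0}$, within each of which $\|\psi^{w}_{a,b}-\Id\|\leq\eta_{0}/2$. Fix $r\in(0,1]$. For $n,n'$ large, Proposition~\ref{prop dist} applies on these intervals with the radii $r,r/8,\dotsc,r/8^{J-1}$, and yields
\[
S^{\zeta^{n}}_{s,t}f\leq S^{\zeta^{n'}}_{s,t}R_{r}f\leq S^{\zeta^{n'}}_{s,t}f+\omega(r)\quad\text{for all }t\in[s,T].
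\]
Hence the sequence is uniformly Cauchy.
\end{proof}

We denote the limit by $S^{w}_{s,t}f$, and write $u^{w}(\cdot,t)=S^{w}_{0,t}u_{0}$. Interlacing two sequences shows that the limit does not depend on the choice of $\zeta^{n}$. In particular, \emph{$S^{w}_{s,t}$ depends only on the increments of $w$ in $[s,t]$}. By \eqref{speed}, $R_{-2J}f\leq S^{w}_{s,t}f\leq R_{2J}f$, so $S^{w}_{s,t}$ maps $\cC$ into itself. Properties \eqref{axioms} and \eqref{speed}, as well as Proposition~\ref{prop dist}, pass to the limit and hold for all admissible paths.

\begin{lemma}\label{lem incl}
Let $f,f'\in\cC$. Each of the inclusions
\[
\{f\geq0\}\subset\{f'\geq0\},\qquad\{f>0\}\subset\{f'>0\},\qquad\{f\geq0\}\subset\{f'>0\}
\]
implies the same inclusion for $S^{w}_{s,t}f$ and $S^{w}_{s,t}f'$.
\end{lemma}

\begin{proof}
The range of $(f,f')$ is compact. Hence there is a continuous nondecreasing $\vartheta$ with $\vartheta(0)=0$ such that $\vartheta\circ f\leq f'$ in the first case, and $f\leq\vartheta\circ f'$ in the second. We conclude by \eqref{axioms}. In the third case, $\{f\geq0\}\subset\{f'-\kappa\geq0\}$ for some $\kappa>0$, and the first case applies.
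\end{proof}

\section{Geometric uniqueness}

In this section we assume the hypotheses of Theorem~\ref{mainthm} and \eqref{sdist}; thus $u_{0}$ is $1$-Lipschitz. After multiplying $c$ by a positive number, we can fix $r_{1}\in(0,1/4)$ such that, on $\{|u_{0}|\leq4r_{1}\}$, we have $H_{c}(x,p)\geq|p|$ in case (a), while in case (b) the function $u_{0}$ is $C^{2}$ there and $H_{c}(x,Du_{0})\geq1$.

\subsection{Reversing the order of the extremal evolutions}

\begin{lemma}\label{lem swap}
There is $M\geq1$ such that for every $\Lambda\geq1$ there is $\rho_{0}>0$ with the following property. Let $0<\rho\leq\rho_{0}$, $0\leq\theta\leq\rho^{2}$, $\tau=\theta+\rho^{2}$ and $\zeta(t)=M\rho^{-1}(t-\theta)_{+}\,c$. If $w$ is admissible, $|w-\zeta|\leq2\rho$ on $[0,\tau]$ and $[w]_{0,\tau}\leq\Lambda\rho$, then
\[
\{u^{-w}(\cdot,\tau)\geq-\rho\}\subset\{u^{w}(\cdot,\tau)>\rho\}.
\]
\end{lemma}

\begin{proof}
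Throughout the proof, $\rho_{0}$ is taken small in terms of $M$ and $\Lambda$. By \eqref{euler}, for $t\leq\tau$,
\[
\|\psi^{\pm w}_{0,t}-\psi^{\pm\zeta}_{0,t}\|\leq C\rho+C(\Lambda^{2}+M^{2})\rho^{2}<\eta_{0}C_{2}\rho,
\]
where $C_{2}$ is independent of $M$ and $\Lambda$. Proposition~\ref{prop dist} with $r=C_{2}\rho$ gives $|u^{\pm w}-u^{\pm\zeta}|\leq C_{2}\rho$ at time $\tau$. Setting $a=(C_{2}+2)\rho$, it is therefore enough to prove that, for each $x\in\R^{N}$,
\begin{equation}\label{alternative}
u^{\zeta}(x,\tau)\geq a\qquad\text{or}\qquad u^{-\zeta}(x,\tau)\leq-a.
\end{equation}
If $|u_{0}(x)|\geq r_{1}$, this follows from \eqref{speed} with $r=r_{1}/4$. Assume that $|u_{0}(x)|<r_{1}$.

\emph{Case 1: condition} (a) \emph{holds.} By porosity, there is $y\in B_{M\rho/2}(x)$ with $|u_{0}(y)|\geq\kappa_{0}M\rho/2$. We choose $M$ so that $\kappa_{0}M/2\geq C_{2}+2C_{1}+3$. If $u_{0}(y)>0$, then $u_{0}\geq a$ on $\oB_{(2C_{1}+1)\rho}(y)$. Put
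\[
\varrho(t)=(2C_{1}+1)\rho-\frac{C_{1}t}{\rho}+\frac{M(t-\theta)_{+}}{\rho}.
\]
Since $\tau\leq2\rho^{2}$, we have $\varrho\geq\rho$ on $[0,\tau]$ and $\varrho(\tau)\geq M\rho>|x-y|$. The balls $\oB_{\varrho(t)}(y)$ stay in $\{|u_{0}|\leq4r_{1}\}$, where $H_{c}\geq|p|$. Lemma~\ref{lem balls} gives the first inequality in \eqref{alternative}. If $u_{0}(y)<0$, the same argument and Remark~\ref{rem sym} give the second one.

\emph{Case 2: condition} (b) \emph{holds.} Let $\ell(t)=-Ct+M\rho^{-1}(t-\theta)_{+}$. For $C$ large, independent of $M$ and $\rho$, the function $u_{0}+\ell$ is a classical subsolution of \eqref{pde} in $\{|u_{0}|<4r_{1}\}$. As $|\ell|<r_{1}$ on $[0,\tau]$, its truncation at the levels $\pm2r_{1}$ is a subsolution in the whole space. Comparing it with the same truncation of $u^{\zeta}$, we get $u^{\zeta}(x,\tau)\geq u_{0}(x)+M\rho/2$. In the same way, $u^{-\zeta}(x,\tau)\leq u_{0}(x)-M\rho/2$. Hence \eqref{alternative} holds if $M\geq2(C_{2}+2)$.
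\end{proof}

\subsection{The coupling}

\begin{prop}\label{prop coupling}
There are $C,\gamma>0$ with the following property. Let $t,\delta>0$, let $K\subset\R^{N}\times[t,+\infty)$ be nonempty and compact, and let $Y$ be either $\max_{K}u$ or $\min_{K}u$. Then
\[
\PP(|Y|\leq\delta)\leq C\Bigl(\frac{\delta}{\min\{1,\sqrt t\}}\Bigr)^{\gamma}.
\]
\end{prop}

\begin{proof}
Let $M$ be given by Lemma~\ref{lem swap}. Let $\mathcal E$ be the set of admissible paths $w$ such that $|w(s)-Msc|\leq1$ for $s\in[0,1]$ and $[w]_{0,1}<\Lambda-1$. The first condition has positive Wiener measure, so we can fix $\Lambda\geq2$ such that $q=\PP(W\in\mathcal E)\in(0,1)$. This determines $\rho_{0}$. For $j\geq0$, define
\[
\rho_{j}=\Lambda^{j}\delta,\qquad\theta_{j}=\min\bigl\{\rho_{j}^{2},\ \inf\{s:[W]_{0,s}\geq\rho_{j}\}\bigr\},\qquad\tau_{j}=\theta_{j}+\rho_{j}^{2}.
\]
Let $E_{j}\in\cF_{\tau_{j}}$ be the event that the path $s\mapsto\rho_{j}^{-1}(W(\theta_{j}+\rho_{j}^{2}s)-W(\theta_{j}))$ belongs to $\mathcal E$. By the strong Markov property and scaling, $E_{j}$ has probability $q$ and is independent of $\cF_{\theta_{j}}$. On $E_{j}$ we have $[W]_{0,\tau_{j}}<\rho_{j+1}$ and $\tau_{j}<\rho_{j+1}^{2}$, whence $\tau_{j}\leq\theta_{j+1}$. Thus $E_{j}\in\cF_{\theta_{j+1}}$, and the events $E_{j}$ are independent. Moreover, since $|W|\leq\rho_{j}$ on $[0,\theta_{j}]$, on $E_{j}$ the path $W$ satisfies the hypotheses of Lemma~\ref{lem swap} with $\rho=\rho_{j}$ and $\theta=\theta_{j}$, provided that $\rho_{j}\leq\rho_{0}$.

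Let $n$ be the number of indices $j\geq0$ with $\rho_{j}\leq\min\{\rho_{0},\sqrt{t/2}\}$, and let $E=\bigcup_{j<n}E_{j}$. On $E$, let $\tau=\tau_{j}$ for the first $j$ such that $E_{j}$ occurs; outside $E$, let $\tau=t$. Then $\tau\leq t$ is a stopping time, and so
\[
W'(s)=\begin{cases}-W(s)&\text{if }s\leq\tau,\\ W(s)-2W(\tau)&\text{if }s\geq\tau\end{cases}
\]
is a Brownian motion. On $E$, Lemma~\ref{lem swap} and the inequality $\delta\leq\rho_{j}$ give
\[
\{u^{W'}(\cdot,s)\geq-\delta\}\subset\{u^{W}(\cdot,s)>\delta\}
\]
for $s=\tau$. After time $\tau$ the two paths have the same increments. By Lemma~\ref{lem incl}, the inclusion then holds for all $s\geq\tau$, and in particular for all $s\geq t$. Let $Y'$ be defined as $Y$, with $W'$ in place of $W$. On $E$, the inequality $Y'\geq-\delta$ implies $Y>\delta$. Since $Y$ and $Y'$ have the same law,
\[
\PP(|Y|\leq\delta)=\PP(Y'\geq-\delta)-\PP(Y>\delta)\leq1-\PP(E)=(1-q)^{n}.
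\]
We conclude by defining $\gamma$ through $\Lambda^{-\gamma}=1-q$ and observing that $\Lambda^{n}\delta>\min\{\rho_{0},\sqrt{t/2}\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Taking $K=\{(x,t)\}$ gives \eqref{holder}. Hence $\PP(x\in\Gamma_{t})=0$ for every $x$, and $|\Gamma_{t}|=0$ almost surely by Fubini's theorem. Next, almost surely, $\max_{K}u\neq0$ and $\min_{K}u\neq0$ for all closed balls $K\subset\R^{N}\times(0,+\infty)$ with rational center and radius. Each such ball which contains a zero of $u$ therefore contains points where $u$ takes either sign. This proves \eqref{nofat}. The same argument with balls of $\R^{N}\times\{t\}$ gives $\Gamma_{t}=\partial\Omega_{t}$. Finally, if some $\Gamma_{t}$ contained a ball $B_{3r}(x)$ with $r\leq1$, then by \eqref{speed} we would have $B_{r}(x)\subset\Gamma_{s}$ for all $s$ in a right neighborhood of $t$. This is excluded by \eqref{nofat}.
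\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor area}]
Fix $r,t>0$, and let $u^{\pm}$ be the solutions driven by $W^{\pm}(s)=W(s)\pm(rs/t)c$. If $|e|\leq r/t$, then $|\langle e,p\rangle|\leq(r/t)H_{c}(p)$. Thus, for a regular path $\zeta$, the function $u^{\zeta}(x+se,s)$ is a subsolution for the path $\zeta+(rs/t)c$ and a supersolution for the path $\zeta-(rs/t)c$. By comparison and approximation, $u^{-}\leq R_{-r}u\leq R_{r}u\leq u^{+}$ at time $t$. By the Cameron--Martin formula, the probabilities of any event under the laws of $W^{\pm}$ and $W$ on $[0,t]$ differ by at most $|c|r/(2\sqrt t)$. Since $\PP(u(x,t)=0)=0$, we obtain
\[
\PP(\dist(x,\Gamma_{t})\leq r)\leq\PP(u^{+}(x,t)\geq0)-\PP(u^{-}(x,t)>0)\leq\frac{|c|r}{\sqrt t}.
\]
By Fubini's theorem and Fatou's lemma, almost surely, $\liminf_{r\to0+}r^{-1}|(\Gamma_{t}+B_{r})\cap B_{n}|<+\infty$ for every $n$. So the compact set $\Gamma_{t}$ has finite lower Minkowski content, and hence finite $\mathcal H^{N-1}$ measure.
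\end{proof}

\section{Convergence of the discrete flows}

From now on we consider \eqref{model}, which we regard as the equation with $H_{1}=|p|$ driven by $w=\ve W$. Here $\psi^{w}_{s,t}(x,p)=(x-(w(t)-w(s))p/|p|,p)$. By the proof of Proposition~\ref{prop exist}, $u^{\zeta}\to u^{w}$ uniformly whenever regular paths $\zeta$ converge uniformly to $w$.

Let $Z$ be a standard Gaussian vector in $\R^{N}$. For continuous $f$, consider the quantile
\[
T_{h,\xi}f(x)=\sup\bigl\{\lambda:\PP\bigl(f(x+\sqrt{2h}Z)>\lambda\bigr)>\Phi(-\xi)\bigr\}.
\]
The operator $T_{h,\xi}$ is monotone, and it commutes with translations and with continuous nondecreasing functions. In particular, it preserves moduli of continuity. The law of $f(x+\sqrt{2h}Z)$ has connected support, so its quantiles are unique and $T_{h,\xi}(-f)=-T_{h,-\xi}f$. If we define $u^{h}_{0}=u_{0}$ and $u^{h}_{n+1}=T_{h,\xi_{n}}u^{h}_{n}$, then $\Omega^{h}_{n}=\{u^{h}_{n}>0\}$.

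\subsection{The consistency}
One step of the scheme displaces a flat front by $\sqrt{2h}\,\xi$. We compensate for this displacement by setting, for $b\in\R$,
\[
Q_{h,\xi,b}=R_{hb-\sqrt{2h}\xi}\,T_{h,\xi}.
\]

\begin{lemma}\label{lem cons}
Let $b$ range in a bounded set. If $\varphi\in C(\R^{N})$ is smooth near a compact set $K$ and $D\varphi\neq0$ on $K$, then, uniformly on $K$ and for $|\xi|\leq5|\ln h|$,
\begin{equation}\label{cons1}
Q_{h,\xi,b}\varphi=\varphi+h|D\varphi|\Bigl(\dv\frac{D\varphi}{|D\varphi|}+b\Bigr)+o(h).
\end{equation}
For $\varphi_{0}(x)=-|x|^{3}$, $|x|\leq1$, $|\xi|\leq|\ln h|$ and $h$ small,
\begin{equation}\label{cons2}
Q_{h,\xi,b}\varphi_{0}(x)\geq\varphi_{0}(x)-Ch(|x|+h^{1/5}).
\end{equation}
\end{lemma}

\begin{proof}
Put $s=\sqrt{2h}$ and $L=5|\ln h|$. Fix $x$ near $K$ and choose coordinates such that $p=D\varphi(x)=|p|e_{1}$. Write $Z=(Z_{1},Z')$, and let $A_{11}$, $a'$, $A'$ be the corresponding blocks of $D^{2}\varphi(x)$. For fixed $\kappa\neq0$, let
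\[
\lambda=\varphi(x)+s\xi|p|+h(A_{11}\xi^{2}+\tr A'+\kappa).
\]
On the event $\{|Z_{1}|,|Z'|\leq3L\}$, the quantity $\varphi(x+sZ)$ is increasing in $Z_{1}$. By Taylor's formula, it exceeds $\lambda$ exactly when
\[
Z_{1}>\xi+\frac{s}{2|p|}(\kappa-P(Z'))+O(s^{2}L^{3}),\qquad P(Z')=2\xi\langle a',Z'\rangle+\langle A'Z',Z'\rangle-\tr A'.
\]
The complementary event has probability $O(e^{-2L^{2}})=o(s^{2}\Phi'(\xi))$. Moreover, $\EE P(Z')=0$, and $\Phi(-\xi-d)=\Phi(-\xi)-\Phi'(\xi)(d+O(Ld^{2}))$ for $L|d|\leq1$. Integrating first in $Z_{1}$, we obtain
\[
\PP(\varphi(x+sZ)>\lambda)=\Phi(-\xi)-\Phi'(\xi)\Bigl(\frac{s\kappa}{2|p|}+O(s^{2}L^{5})\Bigr).
\]
For small $h$, the last bracket has the sign of $\kappa$. Denoting by $\varphi_{\nu\nu}$ the second derivative in the direction of the gradient, we deduce that, uniformly near $K$,
\[
T_{h,\xi}\varphi=f+o(h),\qquad f=\varphi+s\xi|D\varphi|+\tfrac12s^{2}\xi^{2}\varphi_{\nu\nu}+h(\Delta\varphi-\varphi_{\nu\nu}).
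\]
For small $a$ of either sign, $R_{a}f=f+a|Df|+\frac12a^{2}f_{\nu\nu}+O(|a|^{3})$. Here $|Df|=|D\varphi|+s\xi\varphi_{\nu\nu}+O(s^{2}L^{2})$ and $f_{\nu\nu}=\varphi_{\nu\nu}+O(sL)$. With $a=hb-s\xi$ this gives
\[
Q_{h,\xi,b}\varphi=\varphi+(s\xi+a)|D\varphi|+\tfrac12(s\xi+a)^{2}\varphi_{\nu\nu}+h(\Delta\varphi-\varphi_{\nu\nu})+o(h),
\]
which is \eqref{cons1}. To prove \eqref{cons2}, put $\rho=|x|$.

\emph{Case 1:} $\rho\leq h^{2/5}$. Since $\PP(|Z|\leq3L)>\Phi(L)$, we have $T_{h,\xi}\varphi_{0}\geq R_{-3sL}\varphi_{0}$. Hence $Q_{h,\xi,b}\varphi_{0}(x)\geq-(\rho+CsL)^{3}\geq-Ch^{6/5}$.

\emph{Case 2:} $\rho>h^{2/5}$. Let $h'=h/\rho^{2}\leq h^{1/5}$, so that $|\xi|\leq5|\ln h'|$. By scaling and by \eqref{cons1} on the unit sphere, $Q_{h,\xi,b}\varphi_{0}(x)=\rho^{3}Q_{h',\xi,\rho b}\varphi_{0}(x/\rho)=\varphi_{0}(x)+O(h\rho)$.
\end{proof}

\subsection{Removing the noise}

\begin{proof}[Proof of Theorem~\ref{thm scheme}]
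We prove that, almost surely,
\begin{equation}\label{conv}
u^{h}_{\lfloor t/h\rfloor}(x)\to u(x,t)\quad\text{locally uniformly}.
\end{equation}
Together with Theorem~\ref{mainthm}, this implies both assertions. Fix $T>0$. By L\'evy's modulus of continuity, almost surely, $|\xi_{n}|\leq|\ln h|$ for all small $h$ and all $nh\leq T$. Fix such a path $w=\ve W$, a number $r>0$, and a smooth path $\zeta$ with $|w-\zeta|\leq r$ on $[0,T+1]$. Define
\[
r_{n}=r+(w-\zeta)(nh)\geq0,\qquad b_{n}=\frac{\zeta((n+1)h)-\zeta(nh)}{h},\qquad v_{n}=R_{-r_{n}}u^{h}_{n}.
\]
For $a,a'\geq0$ we have $R_{-a'}\geq R_{a-a'}R_{-a}$. By monotonicity and translation invariance, we also have $R_{-a}T_{h,\xi}\geq T_{h,\xi}R_{-a}$. Since $r_{n}-r_{n+1}=hb_{n}-\sqrt{2h}\,\xi_{n}$, it follows that
\begin{equation}\label{discdist}
v_{n+1}\geq R_{r_{n}-r_{n+1}}R_{-r_{n}}T_{h,\xi_{n}}u^{h}_{n}\geq Q_{h,\xi_{n},b_{n}}v_{n}.
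\end{equation}

Let $\underline v(x,t)$ be the lower limit of $v_{n}(y)$ as $h\to0+$ and $(y,nh)\to(x,t)$. We claim that $\underline v$ is a supersolution of \eqref{pde} for the smooth path $\zeta$. Let $\varphi$ be smooth, with $\varphi\to-\infty$ as $|x|\to+\infty$, and let $\underline v-\varphi$ have a strict global minimum at $(x_{0},t_{0})$, where $0<t_{0}<T$. Along a sequence $h\to0+$, the function $v_{n}(x)-\varphi(x,nh)$ has minimum points $(x_{h},n_{h}+1)$ with $(x_{h},n_{h}h)\to(x_{0},t_{0})$. By \eqref{discdist},
\[
\varphi(x_{h},(n_{h}+1)h)\geq\bigl[Q_{h,\xi_{n_{h}},b_{n_{h}}}\varphi(\cdot,n_{h}h)\bigr](x_{h}).
\]
If $D\varphi(x_{0},t_{0})\neq0$, the supersolution inequality follows from \eqref{cons1}, whose proof is uniform over the functions $\varphi(\cdot,t)$ with $t$ near $t_{0}$. Otherwise, by \cite[Proposition~2.2]{BG}, it suffices to assume that $D^{2}\varphi(x_{0},t_{0})=0$ and to show that $\partial_{t}\varphi(x_{0},t_{0})\geq0$. By Taylor's formula, Young's inequality and the boundedness of $\underline v$, we can then replace $\varphi$ by
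\[
\partial_{t}\varphi(x_{0},t_{0})(t-t_{0})-C\bigl(|x-x_{0}|^{3}+|t-t_{0}|^{3/2}\bigr),
\]
and \eqref{cons2} gives the required inequality. The claim is proved.

To check the initial condition, let $\varphi_{1}=\max\{\varphi_{0}(\cdot-x_{0}),-1\}$. By \eqref{cons2}, $Q_{h,\xi_{n},b_{n}}\varphi_{1}\geq\varphi_{1}-Ch$ in $\R^{N}$. For each $\kappa>0$ there is $C_{\kappa}$ such that $v_{0}\geq v_{0}(x_{0})-\kappa+C_{\kappa}\varphi_{1}$. Iterating \eqref{discdist}, we get $\underline v(x_{0},0)\geq v_{0}(x_{0})=R_{-r}u_{0}(x_{0})$.

By comparison, $\underline v(\cdot,t)\geq S^{\zeta}_{0,t}R_{-r}u_{0}$ for $t<T$. The right-hand side tends to $u(\cdot,t)$ as $r\to0+$. Since $u^{h}_{n}\geq v_{n}$, the lower half-relaxed limit of $u^{h}_{n}$ is at least $u$. The same argument for $-u_{0}$ and $-w$ shows that the upper half-relaxed limit is at most $u$, and \eqref{conv} follows.
\end{proof}

\section{Evolution of negligible fronts}

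\subsection{The critical intensity}

\begin{proof}[Proof of Theorem~\ref{thm null}\,\textup{(i)}]
If $\ve^{2}=2$, then $\Phi(-\xi_{n})$ is uniformly distributed on $(0,1)$ and independent of $u^{h}_{n}$. The integral of a quantile function is the mean, so $\EE[u^{h}_{n+1}\,|\,\cF_{nh}]=e^{h\Delta}u^{h}_{n}$. By \eqref{conv} and dominated convergence, $\EE u(\cdot,t)=e^{t\Delta}u_{0}$. The proof of \eqref{conv} is valid for every datum in $\cC$, so we may apply this identity to $\vartheta\circ u_{0}$ for all continuous nondecreasing $\vartheta$. By \eqref{axioms}, $u(x,t)$ then has the same law as $u_{0}(x+\sqrt{2t}Z)$. This gives the formula for $\PP(x\in\Gamma_{t})$. If $|\Gamma_{0}|=0$, then $|\Gamma_{t}|=0$ almost surely by Fubini's theorem. By \eqref{speed}, an interior point of any $\Gamma_{t}$ would persist up to a rational time, which proves the last assertion.
\end{proof}

\subsection{Fattening at all other intensities}
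For a bounded open set $U=\{f>0\}$ and a compact set $A=\{f'\geq0\}$, where $f,f'\in\cC$, put $O_{t}(U)=\{S^{w}_{0,t}f>0\}$ and $X_{t}(A)=\{S^{w}_{0,t}f'\geq0\}$. By Lemma~\ref{lem incl}, these sets do not depend on $f$ and $f'$. If open sets $U_{n}$ increase to $U$, they eventually contain $\{f\geq\kappa\}$, for each $\kappa>0$. If compact sets $A_{n}$ decrease to $A$, they are eventually contained in $\{f'>-\kappa\}$. Hence
\begin{equation}\label{monotone}
O_{t}(U)=\bigcup_{n}O_{t}(U_{n}),\qquad X_{t}(A)=\bigcap_{n}X_{t}(A_{n}).
\end{equation}

Spheres evolve explicitly. The solution with datum $\max\{\varrho(0)-|x-z|,-1\}$ is nonnegative on $\oB_{\varrho(t)}(z)$ and nonpositive outside $B_{\varrho(t)}(z)$, where
\begin{equation}\label{radius}
\varrho(t)=\varrho(0)-\int_{0}^{t}\frac{N-1}{\varrho(s)}\,ds+w(t).
\end{equation}
This is classical for regular paths as long as $\varrho>0$. It passes to $w=\ve W$ by approximation, and holds up to the first zero of $\varrho$ by continuity. By It\^o's formula, $\varrho^{\beta}$ is a local martingale for
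\[
\beta=1+\frac{2(N-1)}{\ve^{2}}.
\]
Thus, if $\varrho(0)=a\ell$ and $0<a<b$, then $\varrho$ reaches $b\ell$ before $0$ with probability $(a/b)^{\beta}$. The exit time $\tau_{\ell}$ from $(0,b\ell)$ is finite and has the law of $\ell^{2}\tau_{1}$. Note that $\beta=N$ exactly when $\ve^{2}=2$. In all other cases, the mismatch between probability and volume allows us to discard almost all of a set at almost no cost. Define
\[
\pi(U)=\PP\bigl(\oB_{1}\subset O_{1}(U)\bigr).
\]

\begin{lemma}\label{lem thin}
Assume that $\ve^{2}\neq2$. For each bounded open set $U$ and each $\eta>0$ there is an open set $V\Subset U$ such that $|\overline V|\leq\eta$ and $\pi(V)\geq\pi(U)-\eta$.
\end{lemma}

\begin{proof}
By \eqref{monotone} and the compactness of $\oB_{1}$, it is enough to find an open set $V\subset U$ for which $|V|$ and $\pi(U)-\pi(V)$ are arbitrarily small. Write $U=\{f>0\}$ with $f\in\cC$, and let $v(\cdot,t)=S^{w}_{0,t}f$. Let $\delta\in(0,1/4)$ and $n=\lceil\delta^{-(N+\beta)/2}\rceil$.

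\emph{Case 1:} $\beta>N$. We make small holes in $U$. Let $D\subset U$ be a finite union of closed cubes with $|D|\geq|U|/2$. For $z\in D\cap\ell\mathbb Z^{N}$, let $v_{z}$ be the solution with datum $\delta\ell+\min\{|x-z|-2\delta\ell,1\}$. Set
\[
U_{\ell}=U\setminus\bigcup_{z}\oB_{\delta\ell}(z)=\bigl\{\min\{v,\min_{z}v_{z}\}(\cdot,0)>0\bigr\}.
\]
By Remark~\ref{rem sym}, $v_{z}\geq\delta\ell$ outside $B_{\varrho(t)}(z)$, where $\varrho$ solves \eqref{radius} with the path $-w$ and $\varrho(0)=2\delta\ell$. Let $\tau_{\ell}$ be its exit time from $(0,\ell/2)$. Consider the event that $\varrho(\tau_{\ell})=0$, $\tau_{\ell}\leq1$ and $v>0$ on $(D+\oB_{\ell})\times[0,\tau_{\ell}]$. As $\ell\to0+$, its probability tends to $1-(4\delta)^{\beta}$.

On this event the balls $B_{\varrho(t)}(z)$ remain disjoint. Hence there is $\kappa\in(0,\delta\ell]$ such that, at every point of $\R^{N}\times[0,\tau_{\ell}]$, at most one of the functions $v$, $v_{z}$ is smaller than $\kappa$. For the solutions driven by a regular path close to $w$, at most one is less than or equal to $\kappa/2$. Near any point, their minimum with $\kappa/2$ is then a truncation of just one of them, and so it is a solution. In the limit, $\min\{v,\min_{z}v_{z},\kappa/2\}$ is a solution on $[0,\tau_{\ell}]$ for the path $w$. At time $\tau_{\ell}$ it equals $\min\{v,\kappa/2\}$. Therefore $O_{1}(U_{\ell})=O_{1}(U)$ on this event.

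We conclude that, for small $\ell$ and a dimensional constant $c_{N}>0$,
\[
|U_{\ell}|\leq(1-c_{N}\delta^{N})|U|,\qquad\pi(U_{\ell})\geq\pi(U)-2(4\delta)^{\beta}.
\]
We perform this operation $n$ times in succession. Since $n\delta^{N}\to+\infty$ and $n\delta^{\beta}\to0$ as $\delta\to0+$, the resulting set has the required properties.

\emph{Case 2:} $\beta<N$. We plant small seeds in $U$. Given an open set $V\subset U$, let
\[
V_{\ell}=V\cup\Bigl(U\cap\bigcup_{z\in\ell\mathbb Z^{N}}B_{2\delta\ell}(z)\Bigr).
\]
For small $\ell$ we have $|V_{\ell}|\leq|V|+C\delta^{N}|U|$, with $C=C(N)$. Let $\varrho$ solve \eqref{radius} with $\varrho(0)=\delta\ell$, let $\tau_{\ell}$ be its exit time from $(0,\sqrt N\ell)$, and let $G_{\ell}=\{\varrho(\tau_{\ell})=\sqrt N\ell\}$. This event has probability $q=(\delta/\sqrt N)^{\beta}$.

On the event $E=\{\oB_{1}\subset O_{1}(U)\}$, the number $\kappa=\min_{\oB_{1}}v(\cdot,1)$ is positive. For small $t$, the set $\{v(\cdot,t)\geq\kappa\}$ lies in the compact subset $\{f\geq\kappa/2\}$ of $U$. On $G_{\ell}$, the set $O_{\tau_{\ell}}(V_{\ell})$ contains $\oB_{\sqrt N\ell}(z)$ for every $z\in\ell\mathbb Z^{N}$ with $B_{2\delta\ell}(z)\subset U$. For small $\ell$, these balls cover $\{f\geq\kappa/2\}$. By Lemma~\ref{lem incl}, applied from time $\tau_{\ell}$, we have $\oB_{1}\subset O_{1}(V_{\ell})$ on $E\cap G_{\ell}$, outside an event whose probability tends to zero with $\ell$. The same inclusion holds on $E'=\{\oB_{1}\subset O_{1}(V)\}\subset E$. Thus
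\[
\pi(V_{\ell})\geq\pi(V)+\PP((E\setminus E')\cap G_{\ell})-o(1).
\]
The event $G_{\ell}$ differs from $G_{\ell}\cap\{\tau_{\ell}\leq\ell\}\in\cF_{\ell}$ by an event of probability $o(1)$. By backward martingale convergence and Blumenthal's zero-one law, $\PP(E\setminus E'\,|\,\cF_{\ell})\to\PP(E\setminus E')$ in $L^{1}$. Consequently,
\[
\limsup_{\ell\to0+}\bigl(\pi(U)-\pi(V_{\ell})\bigr)\leq(1-q)\bigl(\pi(U)-\pi(V)\bigr).
\]
Starting from the empty set and performing this operation $n$ times, we obtain $V$ with $|V|\leq Cn\delta^{N}|U|$ and $\pi(U)-\pi(V)\leq(1-q)^{n}+\delta$. Now $n\delta^{N}\to0$ and $nq\to+\infty$ as $\delta\to0+$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm null}\,\textup{(ii)}]
Let $\eta\in(0,1/3)$. By \eqref{radius}, a large ball $U_{0}$ satisfies $\pi(U_{0})\geq1-\eta$. Lemma~\ref{lem thin} gives open sets $U_{n+1}\Subset U_{n}$ with $|\overline U_{n}|\to0$ and $\pi(U_{n})\geq1-2\eta$. The compact set $A=\bigcap_{n}\overline U_{n}$ has zero measure, and by \eqref{monotone}
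\begin{equation}\label{survive}
\PP\bigl(\oB_{1}\subset X_{1}(A)\bigr)\geq1-2\eta.
\end{equation}

It remains to make $A$ a part of the boundary of an open set whose own evolution avoids $\oB_{1}$. Since $A$ is nowhere dense, there is a bounded sequence of distinct points $x_{j}\notin A$ whose set of accumulation points is $A$. We choose radii $r_{j}\leq1/j$ inductively, so that the balls $\oB_{r_{j}}(x_{j})$ avoid $A$, the other points $x_{i}$ and each other, and so that $D_{j}=\bigcup_{i\leq j}B_{r_{i}}(x_{i})$ satisfies
\begin{equation}\label{die}
\PP\bigl(\oB_{1}\cap O_{1}(D_{j})\neq\emptyset\bigr)<\eta.
\end{equation}
This is true for $D_{0}=\emptyset$. Assume it for $D_{j}$. Let $v$ be the solution whose datum is positive exactly on $D_{j}$ and is normalized as in \eqref{sdist} for the porous front $\partial D_{j}\cup\{x_{j+1}\}$. Put $Y=\max_{\oB_{1}}v(\cdot,1)$, so that $\PP(Y>0)<\eta$. By Proposition~\ref{prop coupling}, $\PP(Y>-\delta)<\eta$ for small $\delta$. Since $D_{j}\cup B_{\delta}(x_{j+1})\subset\{v(\cdot,0)>-\delta\}$, every sufficiently small $r_{j+1}$ is suitable.

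Let $\Omega_{0}=\bigcup_{j}D_{j}$. Its boundary $\Gamma_{0}=A\cup\bigcup_{j}\partial B_{r_{j}}(x_{j})$ has zero measure. By \eqref{monotone}, \eqref{survive} and \eqref{die}, with probability at least $1-3\eta$,
\[
\oB_{1}\subset X_{1}(\overline\Omega_{0})\setminus O_{1}(\Omega_{0})=\Gamma_{1}.
\]
Since $\eta$ is arbitrary, Theorem~\ref{thm null} is proved.
\end{proof}

\end{document}
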